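\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{question}[equation]{Question}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{convention}[equation]{Convention}
\newtheorem{assumption}[equation]{Assumption}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\graph}{Graph}
\DeclareMathOperator{\diver}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Lcal}{\mathcal{L}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Mcal}{\mathcal{M}}
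\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\cyl}{\mathrm{Cyl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathbf{e}}
\newcommand{\tq}{\mathbf{t}}
\newcommand{\Rot}{\mathsf{R}}
\newcommand{\Fr}{\mathsf{F}}
\newcommand{\Qt}{\mathsf{Q}}
\newcommand{\Jf}{\mathsf{J}}

\begin{document}

\title[Topology of immersed free boundary minimal surfaces]{The Topology of Free Boundary Minimal Surfaces Immersed in the Unit 3-Ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a PDE gluing construction which imposes no symmetry, we prove that every compact connected surface with boundary, orientable or not, admits a free boundary minimal immersion into the Euclidean unit 3-ball in each regular homotopy class, with the single exception of the M\"obius band. If the Euler characteristic is negative, each class contains infinitely many such immersions, of unbounded area. The surfaces consist of long chains of nearly equatorial disks which branch according to a trivalent graph.
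\end{abstract}
\maketitle

\section{Introduction}

\subsection*{The general framework}

A compact surface immersed in the Euclidean unit ball $\B^3$ is \emph{free boundary minimal} (FBM) if it is minimal and meets $\partial\B^3$ orthogonally along its boundary. The study of these surfaces has been guided by the theory of closed minimal surfaces in the round sphere $\Sph^3$. There a basic theorem of Lawson \cite{Lawson} says that every closed orientable surface can be minimally embedded, and that every closed surface except the projective plane can be minimally immersed.

For embedded FBM surfaces much of the corresponding theory is in place. Karpukhin, Kusner, McGrath, and Stern \cite{KKMS} realized every orientable topological type, and Fraser and Li \cite{FL} proved that the embedded examples of a given type form a compact set. The equatorial disk is the only FBM disk, even among immersions, by Nitsche \cite{Nitsche}. The critical catenoid is the only embedded FBM annulus, by Parise and Zhu \cite{PZ} and by independent work of Chodosh and Gianocca described there.

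Less is known about immersions. Fern\'andez, Hauswirth, and Mira \cite{FHM}, and Kapouleas and McGrath \cite{KM}, found infinitely many immersed FBM annuli. Toro \cite{Toro} answered a question from \cite{FHM} by proving that there is no FBM M\"obius band in $\B^3$. To our knowledge no nonorientable example of any type has appeared in the literature (see \cite{Toro,Toro2}). This leaves the counterpart of the second half of Lawson's theorem.

\begin{question}
\label{Q}
Which compact surfaces admit an FBM immersion into $\B^3$, and which of them admit infinitely many?
\end{question}

In this article we answer Question \ref{Q} completely.

\subsection*{Brief discussion of the results}

The results are stated in Theorem \ref{Tmain} and Corollaries \ref{Cmain} and \ref{Csphere}. For a compact connected surface $\Sigma$ with nonempty boundary they give the following.
\begin{enumerate}
\item $\Sigma$ admits an FBM immersion into $\B^3$ if and only if it is not the M\"obius band. Unless $\Sigma$ is the disk or the M\"obius band, it admits infinitely many with noncongruent images.
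\item There is no finer obstruction from the topology of immersions. If $\Sigma$ is not the M\"obius band, then every immersion $\Sigma\to\R^3$ is regularly homotopic to an FBM immersion into $\B^3$.
\item If $\chi(\Sigma)<0$, each regular homotopy class contains FBM immersions of arbitrarily large area and curvature which do not cover any other surface. If $\chi(\Sigma)\le-2$ they have no symmetries.
\end{enumerate}
Item (iii) holds in every geodesic ball of $\R^3$, $\Sph^3$, or $\mathbb H^3$. Applying it to the hemisphere and reflecting, we obtain infinitely many minimal immersions into $\Sph^3$ of each closed surface of negative even Euler characteristic.

Earlier gluing constructions in $\B^3$ rely on symmetry and, apart from the annuli of \cite{KM}, need large genus or many boundary components. We refer for a survey to Platt, Schulz, and Wood \cite{PSW}, who obtain an embedded example without symmetries by a computer-assisted proof. Our construction reaches low topology, for example the projective plane with two holes and the Klein bottle with one hole, because its large parameter is the area. The surfaces are far from embedded.

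\subsection*{Outline of strategy and main ideas}

We start from the chains of \cite{KM}. These are sequences of nearly equatorial disks, each joined to the next by a half-catenoidal bridge of small size $\tau$ at the boundary. Along a chain the disks turn about a fixed axis, by an angle close to $2\tau|\log\tau|$ per bridge. We allow some disks, the \emph{junctions}, to carry three bridges. We then place a junction at each vertex of a trivalent graph and a chain along each edge, long enough to make one full turn. There are two antipodal positions for each bridge on a junction, and these choices produce every thickening of the graph (Lemma \ref{Lsigns}). Inserting two more disks in a chain changes the regular homotopy class.

The main difficulty is that the number of bridges is of order $1/(\tau|\log\tau|)$, and no symmetry identifies them with one another. Errors could therefore accumulate along a chain and prevent the cycles of the graph from closing up. We deal with this in three steps.

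First, we build every disk and bridge in its own frame, and match neighboring pieces only up to a rotation. The estimates are then local and do not depend on the number of pieces.

Second, we use the torque, which is exactly conserved. It keeps both the size of the bridges and the axis of a chain from drifting, so the failure of a chain to close up is a single angle.

Third, we use the torques of the chains as parameters. They form an $\R^3$-valued flow on the graph, and Lemma \ref{Lflow} shows that varying the flow adjusts all the angles independently. One application of the Schauder fixed point theorem then solves all the equations together.

Several ingredients come from earlier work. Closing up long Delaunay-type pieces along a balanced graph is the idea of Kapouleas's compact constant mean curvature surfaces \cite{Kap91}; see also Butscher \cite{Butscher} for constructions in spheres. The use of conserved fluxes follows Korevaar, Kusner, and Solomon \cite{KKS}. Linearized doubling (LD) solutions were introduced in \cite{Kap17}, and half-catenoidal bridges at the boundary were used in \cite{FPZ,KW,KM}. Our treatment of the Fourier modes on a bridge follows Mazzeo, Pacard, and Pollack \cite{MPP}.

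\subsection*{Organization of the presentation}

Section \ref{Snot} fixes notation and records the equations. Section \ref{Sgraphs} contains the combinatorial and finite-dimensional part of the argument. The disks and the bridges are studied in Sections \ref{Sdisks} and \ref{Sbridges}, and their mismatch in Section \ref{Sconf}. Section \ref{Smain} contains the fixed point argument and the main results. The Appendix treats the effect of a small rotation on a graph.

\section{Notation and Conventions}
\label{Snot}

\subsection*{General notation and conventions}

\begin{convention}
\label{con}
The number $c$ introduced below and the data of Section \ref{Sgraphs} are fixed first. Then $\eps>0$ is taken as small as needed in terms of them. Constants $C$ and the symbols $O(\cdot)$ and $o(1)$, which refer to $\eps\to0$, depend only on the fixed data. In particular they are uniform over all pieces and parameters of the construction. We set
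\[
r_1:=\eps^{1/2},\qquad \gamma:=11/10 .
\]
\end{convention}

We work on three kinds of domains, each with a reference metric and a weight $\rho$.
\begin{itemize}
\item On a round two-sphere with marked points, $\rho$ is the distance to those points and the metric is $\rho^{-2}g$.
\item On a cylinder with coordinates $(t,\vartheta)$, $\rho=\eps\cosh t$ and the metric is $dt^2+d\vartheta^2$.
\item On a circle, $\rho=1$ and the metric is $d\vartheta^2$.
\end{itemize}

\begin{definition}[Weighted norms]
Let $|f|_k(q)$ be the $C^{k,1/2}$ norm of $f$, in the reference metric, on the part of the domain within distance $1/10$ of $q$. We put $\|f\|_{k,\beta}:=\sup\rho^{-\beta}|f|_k$, and we write $f=O_k(\omega)$ if $|f|_k\le C\omega$ pointwise. For functions of $\vartheta$, $P_{\ge j}$ is the projection to the Fourier modes of order at least $j$.
\end{definition}

\begin{definition}[Rotations]
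\label{drot}
Let $\e_1,\e_2,\e_3$ be the standard basis of $\R^3$. We identify $\R^2$ with $\e_3^\perp$ and call its vectors horizontal. We use the following elements of $SO(3)$.
\begin{enumerate}
\item $\Rot_V^\theta$ is the right-handed rotation by the angle $\theta$ about a vector $V\neq0$.
\item $\Jf:=\operatorname{diag}(1,-1,-1)$.
\item For a horizontal unit vector $p$ and $s=\pm1$, the \emph{frame} $\Fr[p,s]$ maps $(\e_1,\e_2,\e_3)$ to $(p,\,s\,\e_3\times p,\,s\,\e_3)$.
\item For $b=(b_1,b_2)\in\R^2$, the \emph{tilt} $\Qt_b$ is the exponential of $\xi\mapsto(b\cdot\xi)\e_3-\xi_3b$. Its rotation vector is $b\times\e_3=b_2\e_1-b_1\e_2$.
\end{enumerate}
\end{definition}

\subsection*{The ball as a hemisphere}

Write the points of $\Sph^3$ as $(\xi,\sigma)\in\R^3\times\R$, and let $SO(3)$ act on $\xi$. Fix $c>-1$ and put
\[
g_c:=(1+c|\sigma|)^{-2}g_{\Sph^3},\qquad \B_c:=(\{\sigma\ge0\},g_c).
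\]
The map $x=\xi/(1+\sigma)$ identifies $\B_c$ with the unit ball equipped with the metric $4\big(1+c+(1-c)|x|^2\big)^{-2}|dx|^2$, of constant curvature $1-c^2$. Thus $\B_1=\B^3$ and $\B_0$ is a hemisphere. Up to scaling, every geodesic ball in $\R^3$, $\Sph^3$, or $\mathbb H^3$ is one of the $\B_c$.

We call functions and surfaces \emph{even} if they are invariant under $\sigma\mapsto-\sigma$. Our even surfaces will be parametrized equivariantly over domains with a reflection, with $\sigma=0$ exactly on the fixed curves of that reflection. They therefore meet $\{\sigma=0\}$ orthogonally. Let $\nu$ be a unit normal and $H=\diver\nu$ the mean curvature, both in the round metric, and let $\nu_\sigma$ be the last component of $\nu$. By the conformal transformation law for $H$, the half of the surface lying in $\B_c$ is minimal exactly when
\begin{equation}
\label{Emin}
H=\frac{2c\,\sgn(\sigma)\,\nu_\sigma}{1+c|\sigma|}.
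\end{equation}
Here and below $\sgn(\sigma)$ only multiplies odd functions, and this operation is bounded on $C^{0,1/2}$. The usual Schauder estimates therefore apply to even solutions. The half in $\B_c$ of an even $C^{2,1/2}$ solution is smooth up to the boundary, by regularity for the Neumann problem.

\begin{definition}[Torque]
Consider an arc in a surface in $\B_c$, with a chosen $g_c$-unit conormal $\eta$. Its \emph{torque} is the vector $\tq\in\R^3$ such that $\omega\cdot\tq=\int g_c(\omega\times\xi,\eta)\,ds_{g_c}$ for all $\omega\in\R^3$.
\end{definition}

The torque is $SO(3)$-equivariant. The fields $\omega\times\xi$ are Killing and tangent to $\partial\B_c$. Suppose a compact surface $U\subset\B_c$ is bounded by some arcs, with torques $\tq_i$ for the outward conormal, and by curves along which it meets $\partial\B_c$ orthogonally. The divergence theorem gives
\begin{equation}
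\label{Etorque}
\omega\cdot\sum\nolimits_i\tq_i=-\int_UH_{g_c}\;g_c(\omega\times\xi,\nu_{g_c})\,dA_{g_c}.
\end{equation}

\subsection*{Graphs over the doubled equatorial disk}

Let $S:=\Sph^3\cap\{\xi_3=0\}$, with its round metric $g$. For a function $f$ on a domain in $S$ let
\[
\graph(f):=\Big\{\big(q+f(q)\e_3\big)\big/\sqrt{1+f(q)^2}\Big\}.
\]
If $\Fr=\Fr[p,s]$, then $\Fr^{-1}\graph(f)=\graph(s\,f\circ\Fr)$. We write $\partial_\sigma f:=\langle\nabla f,\nabla\sigma\rangle+\sigma f$ for the $\sigma$-derivative of the one-homogeneous extension of $f$.

\begin{lemma}[The equation for graphs]
\label{Lgraph}
The following hold.
\begin{enumerate}
\item For even $f$, $\graph(f)$ satisfies \eqref{Emin} if and only if $\Lcal_Sf=\Ncal_S(f)$, where
\begin{align*}
\Lcal_Sf&:=\Delta f+2f-\frac{2c\sgn(\sigma)\,\partial_\sigma f}{1+c|\sigma|},\\
\Ncal_S(f)&:=\frac{(\nabla^2f+fg)(\nabla f,\nabla f)}{1+f^2+|\nabla f|^2}
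+2c\sgn(\sigma)\,\partial_\sigma f\Big(\frac1{\sqrt{1+f^2}+c|\sigma|}-\frac1{1+c|\sigma|}\Big).
\end{align*}
\item $\Lcal_S$ is self-adjoint for $dm:=(1+c|\sigma|)^{-2}dA_g$. Its kernel on even functions is spanned by $\xi_1$ and $\xi_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The cone over $\graph(f)$ is the Euclidean graph of the one-homogeneous extension of $f$. At $q\in S$ this extension has gradient $\nabla f+fq$, and its Hessian is $\nabla^2f+fg$ on $T_qS$ and zero in the radial direction. With $W^2=1+f^2+|\nabla f|^2$ we obtain
\[
\nu_\sigma=-\frac{\partial_\sigma f}W,\qquad
H=-\frac{\sqrt{1+f^2}}W\Big(\Delta f+2f-\frac{(\nabla^2f+fg)(\nabla f,\nabla f)}{W^2}\Big),
\]
which gives (i).

For (ii), note that
\[
\Lcal_Sf=(1+c|\sigma|)^2\diver\big((1+c|\sigma|)^{-2}\nabla f\big)+\frac{2f}{1+c|\sigma|}.
\]
The even kernel consists of the Neumann solutions on $\{\sigma\ge0\}$, and we separate variables about the pole. In mode $0$ the regular solution is $\sigma+c$, which violates the Neumann condition. In mode $1$ the regular solutions are spanned by $\xi_1,\xi_2$, which satisfy it. Their radial profile is positive, so the quadratic form of $-\Lcal_S$ is nonnegative in mode $1$ and positive in all higher modes.
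\end{proof}

Near $\e_1$ we use the projective chart of $\Sph^3$ given by
\begin{equation}
\label{Echart}
(y_1,y_2,z):=(\xi_2,\sigma,\xi_3)/\xi_1,\qquad (y_1,y_2)=(r\cos\vartheta,r\sin\vartheta).
\end{equation}
Thus $(r,\vartheta)$ are polar coordinates on $S$ about $\e_1$, even functions are even in $\vartheta$, and $\graph(f)$ is given by $z=\sqrt{1+r^2}\,f$.

\section{Balanced Graphs}
\label{Sgraphs}

\subsection*{Thickenings and flows}

Graphs are finite and connected, and may have multiple edges. Each edge $e$ consists of two half-edges $h$ and $h^*$. A \emph{thickening} of a graph is a surface made of a disk for each vertex and a band, possibly twisted, for each edge.

\begin{lemma}
\label{Lthick}
Every compact connected surface $\Sigma$ with $\partial\Sigma\ne\emptyset$ and $\chi(\Sigma)<0$ is a thickening of a trivalent graph $\Gamma$ with no separating edge.
\end{lemma}

\begin{proof}
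Take the planar graph with two vertices joined by three edges. Twisting $0$, $1$, $2$, or $3$ of the bands gives, respectively, the sphere with three holes, the projective plane with two, the Klein bottle with one, and the torus with one. These are all the surfaces with $\chi=-1$.

If $\chi(\Sigma)\le-2$, cut $\Sigma$ along a nonseparating arc. By induction the result is a thickening of a suitable graph, and $\Sigma$ is recovered by attaching a band. Slide the ends of this band along the boundary until they lie on sides of edge bands. This adds two trivalent vertices and an edge joining them, and every edge still lies on a cycle.
\end{proof}

We fix $\Sigma$ and $\Gamma$ as in \ref{Lthick}. Note that $\Gamma$ has no loops. Let $E$ be its number of edges, and label the half-edges at each vertex $h^1,h^2,h^3$.

\begin{definition}[Flows]
A \emph{flow} $T$ assigns a vector $T_h\in\R^3$ to each half-edge, so that $T_{h^*}=-T_h$ and the three vectors at each vertex have sum zero. For $e=\{h,h^*\}$ we write $|T_e|:=|T_h|$.
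\end{definition}

Since $\Gamma$ has $2E/3$ vertices, the flows form a vector space of dimension $3(E-2E/3+1)=E+3$. Every edge lies on a cycle, so the real-valued flows restrict at any given vertex onto the whole plane of triples with sum zero. It follows that, for a generic flow with horizontal values, no two vectors at the same vertex are linearly dependent. We fix such a horizontal flow $T^0$.

\begin{definition}[Model surfaces]
\label{dmodel}
Given signs $s_h=\pm1$, put
\[
p^0_h:=s_h\,T^0_h\times\e_3/|T_h^0|,\qquad\text{so that}\qquad\Fr[p^0_h,s_h]\,\e_2=T^0_h/|T^0_h| .
\]
Take a copy of the horizontal unit disk for each vertex. For each edge $\{h,h^*\}$, attach a band to short boundary intervals about $p^0_h$ and $p^0_{h^*}$ on the corresponding disks. Both intervals are oriented by the tangent vector $T^0_h$, and we attach the band so that these orientations correspond. We call the resulting thickening $\Sigma[s]$.
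\end{definition}

\begin{lemma}[Choice of signs]
\label{Lsigns}
The signs can be chosen so that $\Sigma[s]$ is diffeomorphic to $\Sigma$.
\end{lemma}

\begin{proof}
Orient the cross-section of each band of a thickening. Orient each vertex disk so that $h^1,h^2,h^3$ occur in this cyclic order, and record by three signs whether the cross-sections agree with the boundary orientation. These signs determine the thickening. It therefore suffices to show that the eight choices of $s$ at a vertex produce all eight triples.

In $\Sigma[s]$ orient each cross-section by $T^0_h$ for one chosen half-edge $h$ of the edge. The vector $T^0_h$ points counterclockwise at $p_h^0$ exactly when $s_h=1$. So, up to signs independent of $s$, the triple is $o(s)\,(s_{h^1},s_{h^2},s_{h^3})$, where $o(s)=\pm1$ is the cyclic orientation of $p^0_{h^1},p^0_{h^2},p^0_{h^3}$.

The three vectors $T_h^0\times\e_3$ have sum zero, so the negative of each lies between the other two. Hence $o(s)$ takes one value when the three signs are equal, and the opposite value otherwise. In particular $o(-s)=o(s)$, and $s\mapsto o(s)s$ is a bijection.
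\end{proof}

We fix signs as in \ref{Lsigns}.

\subsection*{The closing angles}

For a flow $T$ near $T^0$, let $n_v$ be the unit vector near $\e_3$ which is orthogonal to the three vectors at the vertex $v$. Suppose $e=\{h,h^*\}$, with $h$ at $v$ and $h^*$ at $v'$. Both $n_v$ and $n_{v'}$ are orthogonal to $T_h$, so we can define a small angle $\alpha_e$, and then $\Phi_e$, by
\begin{equation}
\label{EPhi}
n_{v'}=\Rot_{T_h}^{\alpha_e}\,n_v,\qquad \Phi_e(T):=2\pi\frac{|T_e|}{|T^0_e|}-2\pi-\alpha_e .
\end{equation}
These do not change if $h$ and $h^*$ are exchanged.

\begin{lemma}[Prescribed closing angles]
\label{Lflow}
There is $\delta\in(0,1)$ such that the following hold.
\begin{enumerate}
\item There are flows $T[\lambda]$, smooth in $\lambda\in[-\delta,\delta]^E$, with $T[0]=T^0$ and $\Phi_e(T[\lambda])=\lambda_e$ for all $e$.
\item At each vertex, for $T=T[\lambda]$ and $\zeta\in\R^2$ with $|\zeta|\le\delta$, there are pairwise linearly independent horizontal unit vectors $p_h$ with $\sum_hs_h|T_h|\,p_h=\zeta$. They are smooth in $(\lambda,\zeta)$ and equal to $p_h^0$ at $(0,0)$.
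\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Phi(T^0)=0$. By the dimension count above, (i) follows from the implicit function theorem once we show that $\ker d\Phi|_{T^0}$ has dimension at most $3$.

Let $\dot T$ be in this kernel, and use dots for the induced derivatives. By \eqref{EPhi},
\[
\dot n_{v'}-\dot n_v=\dot\alpha_e\,\frac{T^0_h\times\e_3}{|T^0_e|},\qquad
\dot\alpha_e=2\pi\,\frac{T^0_h\cdot\dot T_h}{|T^0_e|^2}.
\]
Take the inner product of the first identity with $\dot T_h\times\e_3$ and sum over the edges. Since $\dot T$ is a flow,
\[
\frac1{2\pi}\sum_e|T^0_e|\,\dot\alpha_e^2=-\sum_v\dot n_v\cdot\Big(\sum_{h\text{ at }v}\dot T_h\times\e_3\Big)=0 .
\]
So all the $\alpha_e$ and all the $|T_e|$ are stationary. A nondegenerate triangle is infinitesimally rigid, so at each vertex there is $\omega_v\in\R^3$ with $\dot T_h=\omega_v\times T_h^0$ and $\dot n_v=\omega_v\times\e_3$. Across an edge, $\omega_{v'}-\omega_v$ is parallel to both $T^0_h$ and $\e_3$, and hence vanishes. Thus $\dot T=\omega\times T^0$ for a single $\omega$, which proves (i).

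The equation in (ii) holds at $(0,0)$ because $T^0$ is a flow. Keep $p_{h^1}=p^0_{h^1}$. Since $p^0_{h^2}$ and $p^0_{h^3}$ are independent, the implicit function theorem solves for $p_{h^2}$ and $p_{h^3}$.
\end{proof}

\section{LD Solutions and Disks}
\label{Sdisks}

\subsection*{LD solutions}

Fix a smooth even function $\psi=\psi(\sigma)\ge0$ on $S$, supported in $\{|\sigma|>1/2\}$, with $\int_S\psi\,\xi_1^2\,dm=2\pi$. The functions $\psi\,\mu\cdot\xi$, for $\mu\in\R^2$, will substitute for the kernel of $\Lcal_S$.

\begin{lemma}
\label{LG}
There are an even function $G\in C^{2,1/2}_{\mathrm{loc}}(S\setminus\{\e_1\})$ and a constant $G_0$ such that $\Lcal_SG=-\psi\,\xi_1$ on $S\setminus\{\e_1\}$, and $G=\log r+G_0+O_2(r^{9/10})$ near $\e_1$.
\end{lemma}

\begin{proof}
Let $G'$ be $\log r$ times a fixed radial cutoff function. As a distribution $\Lcal_SG'=2\pi\delta_{\e_1}+F$, where $F=O_0(1/r)$. By \ref{Lgraph}(ii) and the normalization of $\psi$, the function $F+\psi\,\xi_1$ is orthogonal to $\xi_1$ and $\xi_2$. It lies in $L^q$ for all $q<2$. Taking $q$ close to $2$, we find an even $G''\in W^{2,q}\subset C^{0,9/10}$ with $\Lcal_SG''=-F-\psi\,\xi_1$. Put $G:=G'+G''$ and $G_0:=G''(\e_1)$. The expansion follows from scaled Schauder estimates for $G''-G_0$.
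\end{proof}

For the rest of this section we are given two or three frames $\Fr_h=\Fr[p_h,s_h]$, where the points $p_h$ have mutual distances at least $1/C$, and numbers $a_h=O(\eps)$. We write
\[
\Omega:=S\setminus\bigcup\nolimits_h\Fr_h\{r<r_1\},\qquad f_h:=s_h\,f\circ\Fr_h\quad\text{for a function $f$ on $\Omega$}.
\]

\begin{definition}[LD solutions]
\label{dLD}
The \emph{LD solution} determined by these data is $\varphi:=\sum_hs_ha_h\,G\circ\Fr_h^{-1}$.
\end{definition}

By \ref{LG} there are constants $m_h=O(\eps)$, continuous in the data, such that
\begin{equation}
\label{ELD}
\Lcal_S\varphi=-\psi\sum\nolimits_hs_ha_h\,p_h\cdot\xi,\qquad
\varphi_h=a_h\log r+m_h+O_2(\eps r^{9/10})\quad\text{near }\e_1.
\end{equation}

\begin{lemma}[The nonlinear terms on a disk]
\label{LNS}
If $w$ is even on $\Omega$ and $\|w\|_{2,0}\le\eps$, then $f:=\varphi+w$ satisfies $|\nabla f|\le C\eps^{1/2}$, $|\nabla^2f|\le C$, and $\|\Ncal_S(f)\|_{0,-2}\le C\eps^2$.
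\end{lemma}

\begin{proof}
With components taken in $g$-orthonormal frames we have $f=O_0(\eps|\log\eps|)$, $\nabla f=O_0(\eps/\rho)$, and $\nabla^2f=O_0(\eps/\rho^2)$. Now use \ref{Lgraph}(i) and the fact that $\rho^2\ge\eps/C$ on $\Omega$.
\end{proof}

\subsection*{The linearized equation on a disk}

\begin{prop}
\label{Pdisk}
Let $F$ be an even function on $\Omega$, and let $\phi_h$ be even functions of $\vartheta$ with mean zero. There are an even function $w$ on $\Omega$ and a vector $\mu\in\R^2$, depending linearly on $F$ and the $\phi_h$, such that the following hold.
\begin{enumerate}
\item $\Lcal_Sw=F+\psi\,\mu\cdot\xi$ on $\Omega$.
\item $P_{\ge1}w_h=\phi_h$ on $\{r=r_1\}$ for each $h$.
\item $\|w\|_{2,0}+|\mu|\le C\eps^{-1/100}\big(\|F\|_{0,-2}+\max_h\|\phi_h\|_{2,0}\big)$.
\end{enumerate}
\end{prop}

\begin{proof}
Normalize the sum of norms in (iii) to be $1$. Extend $F$ into each removed disk by the inversion $r\mapsto r_1^2/r$, followed by a radial cutoff at the scale $r_1$. For $q=100/99$ the extension satisfies
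\[
\|F\|_{L^q(S)}\le Cr_1^{2/q-2}=C\eps^{-1/100}.
\]
Choose $\mu$ so that $F+\psi\,\mu\cdot\xi$ is orthogonal to $\xi_1$ and $\xi_2$. Let $w'$ be the even solution of $\Lcal_Sw'=F+\psi\,\mu\cdot\xi$ on $S$ which is orthogonal to them. The embedding $W^{2,q}\subset C^0$ and scaled Schauder estimates give $\|w'\|_{2,0}+|\mu|\le C\eps^{-1/100}$ on $\Omega$.

Next, extend $\phi_h-P_{\ge1}w'_h$ from $\{r=r_1\}$ to a bounded harmonic function of $y$ on $\{r\ge r_1\}$. Since the data have mean zero, the extension is $O_2(\eps^{-1/100}r_1/r)$. Cut it off at a small fixed radius and add it to $w'_h$. Doing this for each $h$ produces a function $w$ satisfying (ii) and (iii).

The operator $\Lcal_S-\Delta_y$ has second order coefficients of size $O(r^2)$ and bounded lower order terms. The error in (i) is therefore $O_0(\eps^{-1/100}r_1\rho^{-2})$. As $\eps^{-1/100}r_1=o(1)$, a Neumann series removes it.
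\end{proof}

\section{Catenoidal Bridges}
\label{Sbridges}

\subsection*{Definition and estimates}

Define $\ell>0$ by $\eps\cosh\ell=\eps^{1/4}$, and let $\cyl:=[-\ell,\ell]\times\R/2\pi\Z$. Let $\tau\in[\eps/C,C\eps]$, and on $\cyl$ put
\[
r:=\tau\cosh t,\qquad r_2:=\tau\cosh\ell .
\]
Thus $r_2$ is comparable to $\eps^{1/4}$. In the chart \eqref{Echart}, the catenoid $(r\cos\vartheta,r\sin\vartheta,\tau t)$ has Euclidean unit normal
\[
\nu_0=(-\sech t\cos\vartheta,\,-\sech t\sin\vartheta,\,\tanh t).
\]
Using a fixed cutoff function of $|t|$, interpolate between $\nu_0$ near $t=0$ and $(0,0,\coth t)$ on $\{|t|\ge1\}$. This gives a vector field $Y$ with $Y\cdot\nu_0=1$.

\begin{definition}[Bridges]
Let $u$ be an even function on $\cyl$ with $\|u\|_{2,\gamma}\le\eps^{7/8}$. The \emph{bridge} $K[\tau,u]\subset\Sph^3$ is the surface parametrized in the chart \eqref{Echart} by
\[
X:=(r\cos\vartheta,r\sin\vartheta,\tau t)+uY .
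\]
Its half in $\B_c$ is $\{0\le\vartheta\le\pi\}$, and its \emph{waist} is the arc $\{t=0\}$ in this half. We denote by $\tq[\tau,u]$ the torque of the waist for the conormal pointing towards $\{t<0\}$.
\end{definition}

The rotation $\Jf$ exchanges the two ends:
\begin{equation}
\label{Eflip}
\Jf K[\tau,u]=K[\tau,\bar u],\qquad\tq[\tau,\bar u]=-\Jf\,\tq[\tau,u],\qquad\text{where }\bar u(t,\vartheta):=u(-t,\pi-\vartheta).
\end{equation}
Let $\Lcal_K:=\partial_t^2+\partial_\vartheta^2+2\sech^2t$.

\begin{lemma}[Estimates on a bridge]
\label{Lbridge}
The following hold.
\begin{enumerate}
\item Equation \eqref{Emin} for $K[\tau,u]$ has the form $\Lcal_Ku=\Ncal_K(\tau,u)$, where $\|\Ncal_K(\tau,u)\|_{0,\gamma}\le C\eps^{9/10}$.
\item The top end $\{t\ge1\}$ is $\graph(k)$, where $k:=(\tau t+u\coth t)/\sqrt{1+r^2}$. For $r_1/4\le r\le r_2$,
\[
k=\tau\log(2r/\tau)+O_2(\eps^{7/8}r^\gamma).
\]
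\item $\tq[\tau,u]=\pi\tau\big(\e_2+O(\eps^{7/8})\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\hat\nu$, $\hat A$, and $\hat H$ be the unit normal, second fundamental form, and mean curvature of $X$ in the Euclidean metric of the chart. Passing to the cone as in \ref{Lgraph}, equation \eqref{Emin} becomes
\begin{equation}
\label{Ebridge}
\hat H+\frac{\hat A(X^\top,X^\top)}{1+(X\cdot\hat\nu)^2}=\frac{2c\sgn(y_2)\,\hat\nu_2}{\sqrt{1+|X|^2}+c|y_2|}.
\end{equation}
After scaling by $1/r$, the catenoid and $Y$ have uniformly bounded geometry on unit pieces of $\cyl$, and the perturbation has size $|u|_2/r\le C\eps^{7/8}$. Since the catenoid is minimal and $Y\cdot\nu_0=1$,
\[
-r^2\hat H=\Lcal_Ku+O_0(|u|_2^2/r).
\]
Moreover $|u|_2\le C\eps^{23/20}\le\tau$. Hence $X=O_0(r)$, $\hat A(X^\top,X^\top)=O_0(\eps)$, and $\hat\nu_2=O_0(\eps/r)$. Multiplying \eqref{Ebridge} by $r^2$, we obtain $\Ncal_K=O_0(|u|_2^2/r+\eps r)$. Since $r\ge\eps/C$, this is $O_0(\eps^{9/10}r^\gamma)$, which proves (i).

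Item (ii) follows from $\tau t=\tau\log(2r/\tau)+O_2(\eps^3/r^2)$, because both $\eps^3/r^2$ and $\eps|\log\eps|\,r^2$ are at most $\eps^{7/8}r^\gamma$ in the given range.

On the waist, $\xi=\e_1+O(\eps)$ and $\eta=-\e_3+O(\eps^{7/8})$. The waist has length $\pi\tau(1+O(\eps^{7/8}))$. Since $\e_1\times(-\e_3)=\e_2$, item (iii) follows.
\end{proof}

\subsection*{The linearized equation on a bridge}

\begin{prop}
\label{Pbridge}
Let $F$ be an even function on $\cyl$, and let $\phi_\pm=P_{\ge2}\phi_\pm$ be even functions of $\vartheta$. There is a unique even $u$ with $\Lcal_Ku=F$ and $P_{\ge2}u(\pm\ell,\cdot)=\phi_\pm$ whose modes $0$ and $1$ have zero Cauchy data at $t=0$. It satisfies
\[
\|u\|_{2,\gamma}\le C\big(\|F\|_{0,\gamma}+\eps^{-\gamma/4}\max\nolimits_\pm\|\phi_\pm\|_{2,0}\big).
\]
\end{prop}

\begin{proof}
The homogeneous solutions are $\tanh t$ and $t\tanh t-1$ in mode $0$, and $\sech t$ and $\sinh t+t\sech t$ in mode $1$. In both modes the kernel for variation of constants is therefore bounded by $Ce^{|t|-|t'|}$, for $t'$ between $0$ and $t$. Since $\gamma>1$, this gives the estimate for these modes.

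On the remaining modes $-\Lcal_K$ is coercive, so the Dirichlet problem has a unique solution. Where it is positive, the function $j(t):=\|P_{\ge2}u(t,\cdot)\|_{L^2}$ satisfies $j''\ge2j-\|F(t,\cdot)\|_{L^2}$. On the other hand $(\cosh^\gamma t)''\le\gamma^2\cosh^\gamma t$, and $\gamma^2<2$. The maximum principle then bounds $j$ by the required multiple of $(\eps\cosh t)^\gamma$. Local Schauder estimates complete the proof.
\end{proof}

\section{Configurations and Their Mismatch}
\label{Sconf}

\subsection*{Configurations}

\begin{assumption}
\label{AN}
For each edge $e=\{h,h^*\}$ of $\Gamma$ we are given an integer $N_e$ with
\[
(-1)^{N_e}=s_hs_{h^*},\qquad\Big|N_e-\frac{\pi}{|T^0_e|\,\eps|\log\eps|}\Big|\le4E .
\]
\end{assumption}

Subdivide each edge $e$ into $N=N_e$ \emph{links}, and call the resulting graph $\widehat\Gamma$. The vertices of $\Gamma$ are its \emph{junctions}. The two half-edges of a link are denoted by $h$ and $\bar h$. Orient each $e$ and list the half-edges along it as
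\[
h_1,\bar h_1,h_2,\bar h_2,\dots,h_N,\bar h_N .
\]
We identify $h_1$ and $\bar h_N$ with the two half-edges of $e$ in $\Gamma$. For $i<N$, the half-edges $\bar h_i$ and $h_{i+1}$ meet at a vertex of valence two.

\begin{definition}[Configurations]
\label{dconf}
A \emph{configuration} consists of the following data, each listed with the objects it determines.
\begin{enumerate}[label=\textup{(\alph*)}]
\item A point $\lambda\in[-\delta,\delta]^E$. We put $T:=T[\lambda]$.

\item For each vertex $v$ of $\widehat\Gamma$, a parameter $\zeta_v$ with $|\zeta_v|\le\eps^{1/10}$. At a junction $\zeta_v\in\R^2$, and the points $p_h$ are given by \ref{Lflow}(ii). At a vertex of valence two $\zeta_v\in\R$, both signs are $+1$, $p_{\bar h_i}:=\e_1$, and $p_{h_{i+1}}$ is the horizontal unit vector near $-\e_1$ with $|T_e|\,p_{h_{i+1}}\cdot\e_2=\zeta_v$. In both cases we obtain frames $\Fr_h:=\Fr[p_h,s_h]$ and a domain $\Omega_v$ as in Section \ref{Sdisks}.

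\item For each link $\{h,\bar h\}$ in $e$, a number $\iota_h=\iota_{\bar h}$ with $|\iota_h|\le\eps^{3/2}$, and even functions $u_h$ and $u_{\bar h}=\bar u_h$ on $\cyl$ with $\|u_h\|_{2,\gamma}\le\eps^{7/8}$. We put
\[
\tau_h:=\eps|T_e|+\iota_h,\qquad K_h:=K[\tau_h,u_h],\qquad\tq_h:=\tq[\tau_h,u_h],
\]
and we let $k_h$ be the corresponding function in \ref{Lbridge}(ii).

\item For each half-edge $h$, numbers $\kappa_h$, $\kappa_h'$, $b_{h,2}$ with $|\kappa_h|,|\kappa'_h|\le\eps^{9/8}$ and $|b_{h,2}|\le\eps^{7/8}$. We let $\varphi^v$ be the LD solution at $v$ with $a_h:=\tau_h+\kappa_h$. With $m_h$ as in \eqref{ELD} we put
\begin{equation}
\label{Eb}
b_{h,1}:=m_h-\tau_h\log(2/\tau_h)-\kappa_h'=-\eps|\log\eps|\,|T_e|+O(\eps),
\end{equation}
and $b_h:=(b_{h,1},b_{h,2})$.

\item For each vertex $v$, an even function $w^v$ on $\Omega_v$ with $\|w^v\circ\Fcal_v\|_{2,0}\le\eps^{4/3}$. We put $f^v:=\varphi^v+w^v$.
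\end{enumerate}
In (e), $\Fcal_v$ is a diffeomorphism of $S$ which commutes with $\sigma\mapsto-\sigma$, depends smoothly on $(\lambda,\zeta_v)$, and is independent of $\eps$. It carries the points $p_h$ for $(\lambda,\zeta_v)=(0,0)$ to the actual points $p_h$, and is a rotation about $\e_3$ near each of them.
\end{definition}

Taking $w^v\circ\Fcal_v$ as the variable in (e), the configurations form a convex subset $\Ccal$ of a fixed Banach space. It is compact when the functions are given the $C^{2,1/4}$ topology. For $h$ at $v$ we abbreviate $(f^v)_h$ and $(\varphi^v)_h$ to $f_h$ and $\varphi_h$.

To each vertex $v$ we associate the \emph{disk} $\graph(f^v)$, together with the bridges $\Fr_h\Qt_{b_h}K_h$ for $h$ at $v$. We refer to this placement as the \emph{frame of $v$}. In it, the torque through the bridge $h$, for the conormal pointing away from the disk, is
\begin{equation}
\label{ETtilde}
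\widetilde T_h:=\Fr_h\Qt_{b_h}\tq_h=\pi\eps|T_e|\big(\Fr_h\e_2+o(1)\big).
\end{equation}

\subsection*{Mismatch}

We write $f^{[b]}$ for the function whose graph is $\Qt_b\graph(f)$, as in Lemma \ref{Ltilt}. We compare a disk with a bridge along the boundary circle of each.

\begin{definition}[Mismatch]
The \emph{mismatch} at a half-edge $h$ is the pair of even functions of $\vartheta$
\[
\Mcal_{h,1}:=\big(f_h-k_h^{[b_h]}\big)\big|_{r=r_1},\qquad
\Mcal_{h,2}:=\big(f_h^{[-b_h]}-k_h\big)\big|_{r=r_2},
\]
where $r_2=\tau_h\cosh\ell$. We define $\tilde\kappa_h$, $\tilde\kappa'_h$, $\tilde b_h$ by requiring that $\Mcal_{h,i}$ has mean $\tilde\kappa_h\log r_i+\tilde\kappa_h'$ for $i=1,2$, and that the first mode of $\Mcal_{h,2}$ is $-\tilde b_hr_2\cos\vartheta$.
\end{definition}

\begin{lemma}[Estimates on the mismatch]
\label{Lmis}
For every configuration and every $h$ the following hold.
\begin{enumerate}
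\item $P_{\ge1}\big(k_h^{[b_h]}-\varphi_h\big)=O_2(\eps^{11/8})$ on $\{r=r_1\}$.
\item $P_{\ge2}f_h^{[-b_h]}=O_2(\eps^{49/40})$ on $\{r=r_2\}$.
\item $|\kappa_h-\tilde\kappa_h|+|\kappa_h'-\tilde\kappa_h'|\le C\eps^{23/20}$ and $|b_{h,2}-\tilde b_h|\le C\eps^{9/10}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the index $h$. By \eqref{ELD}, \ref{Lbridge}(ii), and \ref{Ltilt}, on $\{r=r_1\}$ we have
\begin{align*}
\varphi&=a\log r+m+O_2(\eps^{58/40}),\qquad f=\varphi+O_2(\eps^{4/3}),\\
k^{[b]}&=\tau\log(2r/\tau)+b_1+b_2r\cos\vartheta+O_2(\eps^{57/40}).
\end{align*}
Similarly, on $\{r=r_2\}$ we have
\begin{align*}
f^{[-b]}&=a\log r+m-b_1-b_2r\cos\vartheta+O_2(\eps^{49/40}),\\
k&=\tau\log(2r/\tau)+O_2(\eps^{46/40}).
\end{align*}
Since $|b_2|r_1\le\eps^{11/8}$, items (i) and (ii) follow. Subtracting and using \ref{dconf}(d), we find
\[
\Mcal_i=\kappa\log r_i+\kappa'-b_2r_i\cos\vartheta+O(\eps^{23/20}),\qquad i=1,2 .
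\]
The numbers $|\log r_1|$, $|\log r_2|$, and $\log(r_2/r_1)$ are all comparable to $|\log\eps|$, and $\eps^{23/20}/r_2\le C\eps^{9/10}$. This gives (iii).
\end{proof}

\subsection*{The closing defects}

Each bridge appears in the frames of both endpoints of its link. By \eqref{Eflip}, the rotation which carries the copy at $\bar h$ to the copy at $h$ is
\begin{equation}
\label{EU}
\mathsf U_h:=\Fr_h\,\Qt_{b_h}\,\Jf\,\Qt_{b_{\bar h}}^{-1}\,\Fr_{\bar h}^{-1},\qquad\text{and}\qquad\mathsf U_h\widetilde T_{\bar h}=-\widetilde T_h .
\end{equation}
At a junction $v$, let $\mathsf A_v$ be the rotation which takes the directions of $\widetilde T_{h^1}$ and $\widetilde T_{h^1}\times\widetilde T_{h^2}$ to those of $T_{h^1}$ and $T_{h^1}\times T_{h^2}$. By \eqref{ETtilde} and \ref{Lflow}(ii) it is well defined, and
\begin{equation}
\label{EA}
\mathsf A_v\e_3=n_v+o(1).
\end{equation}

\begin{definition}[Closing defects]
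For an edge $e$ of $\Gamma$, oriented from $v$ to $v'$, we put
\[
\mathsf M_e:=\mathsf A_v\,\mathsf U_{h_1}\cdots\mathsf U_{h_N}\,\mathsf A_{v'}^{-1},\qquad
\beta_e:=(\mathsf M_en_{v'})\cdot\frac{T_{h_1}\times n_{v'}}{|T_e|}.
\]
\end{definition}

Note that if $\mathsf M_e=\Rot_{T_{h_1}}^\theta$, then $\beta_e=\sin\theta$.

\section{The Main Theorem}
\label{Smain}

\subsection*{The fixed point theorem}

\begin{definition}[The map $\Jcal$]
\label{dJ}
Given a configuration, we define new data, marked with hats, as follows.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $(\hat w^v,\mu_v)$ is the solution given by \ref{Pdisk} for $F=\Ncal_S(f^v)$ and $\phi_h=P_{\ge1}\big(k_h^{[b_h]}-\varphi_h\big)|_{r=r_1}$. We put
\[
\bar\mu_v:=\sum\nolimits_{h\text{ at }v}s_ha_hp_h-\mu_v .
\]
\item $\hat u_h$ is the solution given by \ref{Pbridge} for $F=\Ncal_K(\tau_h,u_h)$. Its boundary data at the two ends are determined by requiring, for both half-edges of the link, that
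\[
P_{\ge2}\hat u_h(\ell,\cdot)=\tanh\ell\,\sqrt{1+r_2^2}\;P_{\ge2}f_h^{[-b_h]}\big|_{r=r_2}.
\]
\item $\hat\iota_h:=\tau_h-|\tq_h|/\pi$, and $(\hat\kappa_h,\hat\kappa_h',\hat b_{h,2}):=(\kappa_h-\tilde\kappa_h,\;\kappa_h'-\tilde\kappa_h',\;b_{h,2}-\tilde b_h)$.
\item $\hat\zeta_v:=\zeta_v-\bar\mu_v/\eps$ at a junction, and $\hat\zeta_v:=\zeta_v-\bar\mu_v\cdot\e_2/\eps$ at any other vertex.
\item $\hat\lambda_e$ is the point of $[-\delta,\delta]$ nearest to $\lambda_e-\beta_e$.
\end{enumerate}
We denote by $\Jcal$ the map from the old data to the new.
\end{definition}

\begin{lemma}
\label{Lfixed}
$\Jcal$ maps $\Ccal$ to itself and has a fixed point.
\end{lemma}

\begin{proof}
By \ref{Pdisk}, \ref{LNS}, and \ref{Lmis}(i),
\[
\|\hat w^v\|_{2,0}+|\mu_v|\le C\eps^{11/8-1/100}=o(\eps^{4/3}).
\]
By \ref{Pbridge}, \ref{Lbridge}(i), and \ref{Lmis}(ii),
\[
\|\hat u_h\|_{2,\gamma}\le C(\eps^{9/10}+\eps^{38/40})=o(\eps^{7/8}).
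\]
By \ref{Lbridge}(iii), $\hat\iota_h=O(\eps^{15/8})$. By \ref{Lmis}(iii), the numbers $\hat\kappa_h$, $\hat\kappa_h'$, $\hat b_{h,2}$ lie in their ranges. Finally $a_h=\eps|T_e|+O(\eps^{9/8})$, so \ref{dconf}(b) gives $\hat\zeta_v=O(\eps^{1/8})$. Hence $\Jcal(\Ccal)\subset\Ccal$.

The constructions in \ref{Pdisk} and \ref{Pbridge} work without change for the H\"older exponent $1/4$, and the Neumann series in \ref{Pdisk} converges uniformly in the parameters. On sets bounded in the norms of exponent $1/2$, the nonlinear terms, the tilting of graphs, and composition with $\Fcal_v$ and $\Fr_h$ are continuous in the norms of exponent $1/4$, jointly with the parameters. So $\Jcal$ is continuous on the compact convex set $\Ccal$, and Schauder's theorem \cite[Theorem 11.1]{GT} applies.
\end{proof}

\begin{prop}[Properties of a fixed point]
\label{Pfixed}
At a fixed point of $\Jcal$ the following hold.
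\begin{enumerate}
\item Each disk coincides with each of its bridges on the annulus between their boundary circles.
\item All the disks and bridges satisfy \eqref{Emin}.
\item $\mathsf M_e$ is the identity for every edge $e$, and $\lambda=o(1)$.
\end{enumerate}
\end{prop}

\begin{proof}
At a fixed point the bridges satisfy \eqref{Emin}, and
\begin{equation}
\label{Efix}
|\widetilde T_h|=\pi\eps|T_e|,\qquad\Lcal_Sf^v-\Ncal_S(f^v)=-\psi\,\bar\mu_v\cdot\xi .
\end{equation}

\emph{Step 1: the pieces match.} By \ref{dJ}(a) and (b), $P_{\ge1}\Mcal_{h,1}=0$ and $P_{\ge2}\Mcal_{h,2}=0$. By \ref{dJ}(c), $\tilde\kappa_h=\tilde\kappa'_h=\tilde b_h=0$. So the mismatch vanishes. This means that $f_h$ and $k_h^{[b_h]}$ agree on both boundary curves of the annulus in $S$ between $\{r=r_1\}$ and the projection of the top boundary of $\Qt_{b_h}K_h$.

On this annulus $\psi=0$, so both functions solve $\Lcal_Sf=\Ncal_S(f)$. Both have bounded gradient, and $|\nabla^2f_h|\le C$ by \ref{LNS}. Their difference therefore solves a linear, uniformly elliptic equation with uniformly bounded coefficients. The annulus has diameter $o(1)$, so the maximum principle holds on it, and (i) follows.

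\emph{Step 2: the disks are minimal.} At a junction, $\bar\mu_v=0$ by \ref{dJ}(d). At any other vertex we only know that $\bar\mu_v=\bar\mu\,\e_1$ for some $\bar\mu\in\R$. Apply \eqref{Etorque} to the part of the surface in $\B_c$ between the two waists. By \eqref{Efix}, the formula for $H$ in the proof of \ref{Lgraph}, and the $C^1$ smallness of $f^v$,
\[
\widetilde T_{\bar h_i}+\widetilde T_{h_{i+1}}=\pm\,\bar\mu\Big(\int_{\{\sigma>0\}}\psi\,\xi_1\;\xi\times\e_3\,dm+o(1)\Big)=\mp\,\pi\bar\mu\,\big(\e_2+o(1)\big).
\]
By \eqref{ETtilde}, $\widetilde T_{\bar h_i}-\widetilde T_{h_{i+1}}=2\pi\eps|T_e|(\e_2+o(1))$. The two torques have equal length by \eqref{Efix}, so their sum is orthogonal to their difference. Hence $\bar\mu=0$, which proves (ii).

\emph{Step 3: $\mathsf M_e$ is a rotation about $T_{h_1}$.} By (ii) and \eqref{Etorque}, the vectors $\widetilde T_h$ at each vertex have sum zero. At a junction they therefore form a triangle with the same side lengths as the one formed by the vectors $\pi\eps T_h$. Thus
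\begin{equation}
\label{EAT}
\mathsf A_v\widetilde T_h=\pi\eps\,T_h\qquad\text{for each $h$ at a junction $v$}.
\end{equation}
Along an edge, \eqref{EU} gives $\mathsf U_{h_i}\widetilde T_{h_{i+1}}=\widetilde T_{h_i}$ for $i<N$, and $\mathsf U_{h_N}\widetilde T_{\bar h_N}=-\widetilde T_{h_N}$. Since $T_{\bar h_N}=-T_{h_1}$, it follows that $\mathsf M_e$ fixes $T_{h_1}$.

\emph{Step 4: the angle of $\mathsf M_e$.} Let $d_i$ be the unit vector in the direction of $\Fr_{h_i}^{-1}\widetilde T_{h_i}=\Qt_{b_{h_i}}\tq_{h_i}$. By \ref{Lbridge}(iii), $d_i=\e_2+O(\eps^{7/8})$. Let $\mathsf O_i$ be the small rotation with axis orthogonal to $\e_2$ which takes $\e_2$ to $d_i$.

Now let $i<N$, so that $\Fr_{\bar h_i}$ is the identity. The direction of $\widetilde T_{\bar h_i}=-\widetilde T_{h_{i+1}}$ is also $\e_2+O(\eps^{7/8})$. Hence $\Fr_{h_{i+1}}\e_2=-\e_2+O(\eps^{7/8})$, that is, $\Fr_{h_{i+1}}=\Rot_{\e_3}^{\pi+\theta_i}$ with $\theta_i=O(\eps^{7/8})$. Using $\Jf\Qt_b^{-1}\Jf=\Qt_{\Jf b}$ and $\Jf\Rot_{\e_3}^\pi=\Rot_{\e_2}^\pi$, we obtain
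\[
\mathsf V_i:=\mathsf O_i^{-1}\,\Fr_{h_i}^{-1}\,\mathsf U_{h_i}\,\Fr_{h_{i+1}}\,\mathsf O_{i+1}
=\mathsf O_i^{-1}\;\Qt_{b_{h_i}}\;\Qt_{\Jf b_{\bar h_i}}\;\Rot_{\e_2}^\pi\;\Rot_{\e_3}^{\theta_i}\;\mathsf O_{i+1}.
\]
By Step 3, $\mathsf V_i$ fixes $\e_2$ exactly. The five factors other than $\Rot_{\e_2}^\pi$ have rotation vectors of size $O(\eps^{7/8})$, with $\e_2$-components
\[
0,\quad-b_{h_i,1},\quad-b_{\bar h_i,1},\quad0,\quad0 .
\]
These components are unchanged by conjugation with $\Rot_{\e_2}^\pi$, and rotation vectors add up to a quadratic error. By \eqref{Eb}, $\mathsf V_i$ is therefore the rotation about $\e_2$ by the angle
\begin{equation}
\label{Estep}
\pi-b_{h_i,1}-b_{\bar h_i,1}+O(\eps^{7/4})=\pi+2\eps|\log\eps|\,|T_e|+O(\eps).
\end{equation}
By \ref{AN} we have $N\eps=o(1)$, so the errors in \eqref{Estep} add up to $o(1)$. With $\Theta:=2\pi|T_e|/|T^0_e|$ we conclude that
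\[
\mathsf U_{h_1}\cdots\mathsf U_{h_N}=\Fr_{h_1}\,\Rot_{\e_2}^{(N-1)\pi+\Theta}\,\Jf\,\Fr_{\bar h_N}^{-1}+o(1).
\]
Because $(-1)^N=s_{h_1}s_{\bar h_N}$, this rotation takes $\e_3$ to $\Rot^\Theta_{\Fr_{h_1}\e_2}\e_3+o(1)$. Combining this with \eqref{ETtilde}, \eqref{EA}, \eqref{EAT}, and \eqref{EPhi}, we get
\[
\mathsf M_en_{v'}=\Rot_{T_{h_1}}^{\Theta}n_v+o(1)=\Rot_{T_{h_1}}^{\Theta-\alpha_e}n_{v'}+o(1).
\]
Thus $\mathsf M_e$ is the rotation about $T_{h_1}$ by an angle $\Phi_e(T)+o(1)=\lambda_e+o(1)$, and $\beta_e$ is the sine of this angle.

By \ref{dJ}(e), at a fixed point either $\beta_e=0$, or $\lambda_e=\pm\delta$ and $\pm\beta_e<0$. The second alternative is impossible, since $\beta_e=\sin(\lambda_e+o(1))$. So $\beta_e=0$. As $\delta<1$, the angle vanishes, and (iii) follows.
\end{proof}

\subsection*{The main results}

We will use the Smale--Hirsch theorem \cite{Hirsch}: two immersions $\Sigma\to\R^3$ are regularly homotopic if and only if their differentials are homotopic through injective bundle maps $T\Sigma\to\R^3$.

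The cross product extends such a bundle map to an isomorphism $T\Sigma\oplus\Lambda^2T\Sigma\to\R^3$. Two immersions therefore differ by a map $\Sigma\to GL^+(3,\R)$. A connected surface with boundary is homotopy equivalent to a graph, so this map is classified by an element of $H^1(\Sigma;\Z_2)$, the \emph{difference class}. Difference classes are additive, and they vanish exactly for regularly homotopic pairs. In what follows $\B_c$ is identified with the unit ball of $\R^3$ as in Section \ref{Snot}.

\begin{theorem}[Main theorem]
\label{Tmain}
Let $\Sigma$ be a compact connected surface, orientable or not, with $\partial\Sigma\ne\emptyset$ and $\chi(\Sigma)<0$. Let $X_0:\Sigma\to\R^3$ be an immersion, and let $c>-1$. For every sufficiently small $\eps>0$ there is a smooth, proper, free boundary minimal immersion $X_\eps:\Sigma\to\B_c$ with the following properties.
\begin{enumerate}
\item $X_\eps$ is regularly homotopic to $X_0$.
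\item Its area is comparable to $1/(\eps|\log\eps|)$, and the maximum of the norm of its second fundamental form is comparable to $1/\eps$.
\item $X_\eps$ does not factor through a covering map of degree greater than one. If $\chi(\Sigma)\le-2$, the induced metric has no isometry other than the identity.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose integers $N_e$ as in \ref{AN} and a fixed point as in \ref{Lfixed}. Move the pieces in the frame of each junction $v$ by $\mathsf A_v$. Move the pieces in the frame of the $i$-th vertex along an edge starting at $v$ by $\mathsf A_v\mathsf U_{h_1}\cdots\mathsf U_{h_i}$. By \eqref{EU} and \ref{Pfixed}(iii), the two copies of each bridge then coincide. By \ref{Pfixed}(i) and (ii), the halves of the pieces in $\B_c$ fit together to form a compact, properly immersed FBM surface $M$.

\emph{The topology of $M$.} Since $\lambda=o(1)$ and $\zeta_v=o(1)$, at each junction $\mathsf A_v$ is $o(1)$-close to the identity and $p_h=p_h^0+o(1)$. The bridges and disks along an edge $e$ form a band. Choose a core curve for it which follows the radii to the points $p_h$ in the disks and the meridians $\{\vartheta=\pi/2\}$ in the bridges, up to errors $o(1)$ in direction. The torque through every waist of the band is $\pi\eps T_{h_1}$. By \eqref{ETtilde}, the vector $T^0_{h_1}$ is then, up to an angle $o(1)$, tangent to $M$ and orthogonal to the core along its whole length. So the band is attached as in \ref{dmodel}, and $M$ is parametrized by $\Sigma[s]\cong\Sigma$, with $\Gamma$ mapped to the union of the cores.

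\emph{Proof of (i).} Along the core of $e$ the transverse direction stays close to $T^0_{h_1}$, while the tangent turns about it. The tangent turns by about $\pi$ in the positive sense at each bridge, and by \eqref{Estep} its total turning is $\pi N_e+2\pi+o(1)$. At the centers of the junctions, the differential of the parametrization can be taken $o(1)$-close to one which does not depend on the $N_e$.

Suppose now that we replace each $N_e$ by $N_e+2j_e$. Up to homotopy this inserts $j_e$ full rotations along $e$. The difference class of the two immersions in $H^1(\Sigma;\Z_2)=H^1(\Gamma;\Z_2)$ is therefore represented by the cochain $e\mapsto j_e\bmod2$. Assumption \ref{AN} allows, for each $N_e$, both residues modulo $4$ which have the prescribed parity. Hence some choice of residues gives the class of $X_0$. The range in \ref{AN} also allows us to take the $N_e$ pairwise distinct. We make these choices and call the resulting immersion $X_\eps$.

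\emph{Proof of (ii).} The area is comparable to the number of disks, which is given by \ref{AN}. On the disks $|A|\le C$ by \ref{LNS}. On the bridges $|u_h|_2=o(\tau_h)$, so
\begin{equation}
\label{Ecurv}
|A|=\big(\sqrt2+o(1)\big)\,\tau_h\,r^{-2}+O(1).
\end{equation}

\emph{Proof of (iii).} A surface with $\chi=-1$ is not a nontrivial cover, so we may assume $\chi(\Sigma)\le-2$. It suffices to show that every isometry $I$ of the universal cover $\widetilde\Sigma$ is a deck transformation.

By the Gauss equation $I$ preserves $|A|$. By \eqref{Ecurv}, the set $\{|A|\ge\eps^{-3/4}\}$ contains all the lifted waists and lies within distance $C\eps^{7/8}$ of them. Distinct waists are at distance at least $1/C$. So $I$ permutes the waists, up to errors $O(\eps^{7/8})$. One waist separates two others exactly when every path between those two passes within $\eps^{1/2}$ of it, and this remains true with $\eps^{1/2}$ replaced by $2\eps^{1/2}$. The permutation therefore preserves separation, and it defines an automorphism of the tree which covers $\widehat\Gamma$.

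This automorphism preserves the lengths of the chains between junctions. Since the $N_e$ are distinct, it maps lifts of each edge $e$ to lifts of $e$. As $\Gamma$ has more than two vertices, a vertex of $\Gamma$ is determined by its three edges. After composing with a deck transformation we may thus assume that a junction of the tree is fixed. The three chains at any junction have different lengths, so the whole tree is fixed.

Hence $I$ moves points by a bounded distance. Being conformal, it is also an isometry of the lifted hyperbolic metric with geodesic boundary in the conformal class of $X_\eps$. It therefore extends to an isometry of the hyperbolic plane which fixes the limit set of $\pi_1(\Sigma)$ pointwise. This set is infinite, so $I$ is the identity.
\end{proof}

\begin{corollary}[Topological classification]
\label{Cmain}
Let $\Sigma$ be a compact connected surface with nonempty boundary.
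\begin{enumerate}
\item $\Sigma$ admits a free boundary minimal immersion into $\B^3$ if and only if it is not the M\"obius band. In that case every immersion $\Sigma\to\R^3$ is regularly homotopic to such an immersion.
\item $\Sigma$ admits infinitely many such immersions with pairwise noncongruent images if and only if it is neither the disk nor the M\"obius band.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\chi(\Sigma)<0$, apply \ref{Tmain} with $c=1$. By the curvature estimate in \ref{Tmain}(ii), infinitely many of the images are pairwise noncongruent. Three surfaces remain.

The M\"obius band has no FBM immersion into $\B^3$ by \cite{Toro}. The disk has only one regular homotopy class, and every FBM disk is equatorial by \cite{Nitsche}. The annulus has two classes. They are represented by the critical catenoid and by its double cover, whose tangent frames make one and two full turns along the core circle. Infinitely many noncongruent FBM annuli are constructed in \cite{FHM} and \cite{KM}.
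\end{proof}

\begin{corollary}[Closed minimal surfaces in the three-sphere]
\label{Csphere}
Every closed connected surface of negative even Euler characteristic admits a sequence of minimal immersions into the round $\Sph^3$ with pairwise noncongruent images and with areas tending to infinity. In particular this holds for every orientable surface of genus at least two.
\end{corollary}

\begin{proof}
Such a surface is the double of a surface $\Sigma$ as in \ref{Tmain}. For $c=0$, equation \eqref{Emin} is the minimal surface equation of $\Sph^3$. The even extension of $X_\eps$ is therefore a smooth minimal immersion of the double, and \ref{Tmain}(ii) gives the remaining assertions.
\end{proof}

\appendix

\section{Tilted Graphs}

\begin{lemma}
\label{Ltilt}
Let $\eps^{1/2}\le r_0\le C\eps^{1/4}$ and $|b|\le2\eps^{7/8}$. Suppose $f$ is an even function on $\{r_0/4\le r\le4r_0\}\subset S$ with
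\[
f=a\log r+m+O_2(\omega),\qquad|a|\le C\eps,\quad|m|\le C\eps|\log\eps|,\quad0\le\omega\le\eps,
\]
where $a$, $m$, $\omega$ are constants. Then $\Qt_b\graph(f)$ is the graph of an even function $f^{[b]}$, and on $\{r_0/2\le r\le2r_0\}$
\[
f^{[b]}=a\log r+m+b_1+b_2r\cos\vartheta+O_2\big(\omega+\eps^{7/8}r_0^2\big).
\]
\end{lemma}

\begin{proof}
Write $\Qt_b(q+f(q)\e_3)=q'+f'\e_3$ with $q'\perp\e_3$. Since $f=O_2(\eps^{7/8})$, expanding the exponential in \ref{drot}(iv) gives
\[
q'=q+O_2(\eps^{7/4}),\qquad f'=f+b\cdot\xi(q)+O_2(\eps^{21/8}).
\]
In the coordinates $y/r_0$, the map $D:q\mapsto q'/|q'|$ differs from the identity by $O(\eps^{7/4}/r_0)$ in $C^{2,1/2}$. So $D$ is a diffeomorphism onto its image, and $f^{[b]}=(f'/|q'|)\circ D^{-1}$.

Composition with $D^{-1}$ preserves the bounds on the error terms. It changes the smooth function $a\log r+m+b\cdot\xi$ by $O_2(\eps^{21/8}/r_0)$, and $\eps^{21/8}/r_0\le\eps^{7/8}r_0^2$. Finally,
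\[
b\cdot\xi=\frac{b_1+b_2r\cos\vartheta}{\sqrt{1+r^2}}=b_1+b_2r\cos\vartheta+O_2(\eps^{7/8}r_0^2).\qedhere
\]
\end{proof}

The estimate for $D$ is local and uses only the bound $f=O_2(\eps^{7/8})$. It therefore also shows that the whole part $\{r_1/4\le r\le r_2\}$ of the top end of a bridge remains a graph, with bounded gradient, after tilting. This was used in Step 1 of the proof of \ref{Pfixed}.

\end{document}
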